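\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Syn}{\mathrm{Syn}}
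\newcommand{\sSyn}{s\mathrm{Syn}}
\newcommand{\Ny}{\mathcal{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sR}{{}^{s}\mathcal{R}}
\newcommand{\sW}{{}^{s}W}
\newcommand{\sM}{{}^{s}\!M}
\newcommand{\hw}{\hat{W}}
\newcommand{\qperf}{Q^{\mathrm{perf}}}
\newcommand{\ainf}{A_{\inf}}
\newcommand{\gas}{\mathbb{G}_a^{\sharp}}
\newcommand{\gahs}{\mathbb{G}_a^{\widehat{\sharp}}}
\newcommand{\gabar}{\overline{\mathbb{G}_a}}
\newcommand{\red}{\mathrm{red}}

\title{Finite presentation of prismatic $F$-gauges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the category of perfect prismatic $F$-gauges modulo $p^n$, with no restriction on the Hodge--Tate weights, commutes with filtered colimits of rings and satisfies the Grothendieck existence theorem. The $F$-gauges on a proper local complete intersection are parametrized by an Artin stack. For local complete intersections of finite type, we also show that building the syntomification from the sheared Witt vectors does not change its perfect complexes.
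\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper shows that prismatic $F$-gauges modulo $p^n$, of arbitrary Hodge--Tate weights, are objects of finite presentation, and it constructs their moduli stacks.

The question comes from Dieudonn\'e theory. A finite locally free group scheme over $R$ is given by finitely many equations, whereas the ring $W(R)/p^n$ does not commute with filtered colimits in $R$. The sheared Witt vectors $\sW$ of Drinfeld and Lau repair this defect, as explained by Bhatt--Mathew--Vologodsky \cite[Cor.~3.40]{BMV}, and Hoff--Lau \cite{HL} classify $p$-divisible groups with them.

In higher weights, Dieudonn\'e modules give way to \emph{$F$-gauges}. For us these are the perfect complexes on the syntomification $R^{\Syn}$ of Drinfeld and Bhatt--Lurie \cite{Dri24,Bha}. This stack is defined using $W$, and there are no longer any group schemes to suggest that its perfect complexes involve only finitely many data. In weights $\{0,1\}$, Gardner--Madapusi \cite[Th.~H]{GM} prove that $F$-gauges modulo $p^n$ form an Artin stack locally of finite presentation. As they point out, representability in the variable $R$ fails in higher weights, already for the cohomology of the Breuil--Kisin twists. Our first result is that finite presentation survives.

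\begin{theorem}[Finite presentation]\label{thm:fp}
For every $n\geq 1$, the functor
\[ R\longmapsto \Perf(R^{\Syn}\otimes\ZZ/p^n) \]
from $p$-complete animated rings to stable $\infty$-categories commutes with filtered colimits.
\end{theorem}

\begin{example}
Every $F$-gauge modulo $p^n$ over an $\FF_p$-algebra is defined over a finitely generated subalgebra. Every $F$-gauge modulo $p^n$ over $\mathcal{O}_{\mathbb{C}_p}$ is defined over $\mathcal{O}_K$ for a finite extension $K/\mathbb{Q}_p$. The same holds for morphisms and for cohomology classes.
\end{example}

Formal families of $F$-gauges can also be algebraized.

\begin{theorem}[Existence theorem]\label{thm:existence}
Let $R$ be a discrete noetherian ring which is complete with respect to an ideal $J$ containing $p$. Assume that the Frobenius of $R/pR$ is finite. Let $X$ be a proper $R$-scheme, and let $X_\nu\subset X$ be the closed subscheme defined by $J^\nu$. Then
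\[ \Perf(X^{\Syn})\xrightarrow{\sim}\varprojlim_\nu \Perf(X_\nu^{\Syn}), \]
and similarly modulo $p^n$ for every $n$.
\end{theorem}

\subsection{Moduli of $F$-gauges}

Representability holds in all weights if one fixes a proper scheme and varies either the coefficients or a perfect base. Recall that an $F$-gauge on $X$ has a \emph{Hodge complex}. This is a graded perfect complex on $X$, and the degrees that occur in it are the Hodge--Tate weights.

\begin{theorem}[Algebraicity]\label{thm:alg}
Let $k$ be a perfect field of characteristic $p$, and let $X\to\Spec W(k)$ be a proper local complete intersection morphism, not necessarily flat. Fix $n\geq1$.
\begin{enumerate}
\item If $k=\FF_p$, then the functor
\[ A\longmapsto \Perf(X^{\Syn}\otimes A)^{\simeq} \]
on animated $\ZZ/p^n$-algebras is a derived Artin stack locally of finite presentation. Taking Hodge complexes defines a quasi-compact map from it to the stack of graded perfect complexes on $X$.
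\item For any $k$, the functor
\[ k'\longmapsto \Perf\big((X\otimes_{W(k)}W(k'))^{\Syn}\otimes\ZZ/p^n\big)^{\simeq} \]
on perfect $k$-algebras is a perfect Artin stack, locally perfectly of finite presentation.
\end{enumerate}
\end{theorem}

\begin{example}
Part (1) applies to any smooth proper scheme over a finite field or over $\mathcal{O}_K$, for $K/\mathbb{Q}_p$ finite. For $X=\Spec\mathcal{O}_K$, it shows that vector bundles on $\mathcal{O}_K^{\Syn}$ of given rank, with weights in a given interval, form a quasi-compact $p$-adic formal Artin stack. Part (2) is a nonabelian version of the representability of logarithmic de Rham--Witt cohomology by perfect group schemes, which goes back to Milne \cite{Mil}.
\end{example}

\subsection{Comparison with the sheared Witt vectors}

Replacing $W$ by $\sW$ in the prismatization $X^\Delta$ gives the \emph{sheared prismatization} $X^{s\Delta}$ of Bhatt, Kanaev, Mathew, Vologodsky and Zhang \cite{BKMVZ}; see \cite[Rem.~1.21]{BMV} and the introduction of \cite{Dri25}. It is designed to carry more coefficient objects than $X^\Delta$, by dropping the nilpotence of the $p$-curvature. The same replacement makes sense for the syntomification and gives a stack $X^{\sSyn}$ (Definition~\ref{def:sheared} and Construction~\ref{cons:glue}). We prove that here no new objects appear.

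\begin{theorem}\label{thm:sheared}
Let $X$ be a bounded $p$-adic formal scheme which is locally cut out by a finite Koszul-regular sequence in a formal affine space over $W(k)$, for some perfect $\FF_p$-algebra $k$. Then pullback is an equivalence
\[ \Perf(X^{\Syn})\xrightarrow{\sim}\Perf(X^{\sSyn}). \]
\end{theorem}

The hypothesis covers smooth formal schemes over perfect fields, over $\mathcal{O}_K$, and over perfectoid rings. The main step is to show that, on suitable charts, shearing is the same as Nygaard completion (Proposition~\ref{prop:shearedchart} and Corollary~\ref{cor:shearedchart}).

\subsection{A structure theorem}

Theorems \ref{thm:fp}, \ref{thm:existence} and \ref{thm:alg} have a common source. An $F$-gauge modulo $p^n$ amounts to finitely many perfect complexes and differential forms, subject to finitely many equations.

\begin{definition}\label{def:elementary}
Fix $n\geq1$. For a $p$-complete ring $R$ and a $\ZZ/p^n$-algebra $A$, put
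\begin{align*}
\bP(R,A)&=\Perf(R\otimes A)^{\simeq},\\
\bV_j(R,A)&=\{(H,x): H\in\bP(R,A),\ x\in\Omega^\infty(H\otimes_R\wedge^jL_R)\}.
\end{align*}
A space-valued functor of $(R,A)$ is \emph{elementary of order $<m$} if it lies in the smallest full subcategory of functors that contains $\bP,\bV_0,\dots,\bV_{m-1}$ and is closed under finite limits.
\end{definition}

The maps in these finite limits are arbitrary natural transformations. In particular, they may involve the de Rham differential and the Frobenius.

\begin{theorem}[Structure theorem]\label{thm:structure}
Let $[a,b]$ be an interval of length $h=b-a$, and let $m$ be an integer with
\begin{equation}\label{eq:bound} m>\frac{p(h+n-1)}{p-1}. \end{equation}
Then the functor $(R,A)\mapsto\Perf_{[a,b]}(R^{\Syn}\otimes A)^{\simeq}$ of $F$-gauges with weights in $[a,b]$ is elementary of order $<m$.
\end{theorem}

We prove this by showing that such $F$-gauges only see prismatic cohomology modulo the $m$th step $N^m$ of the Nygaard filtration (Theorem~\ref{thm:trunc}). The argument combines two observations. First, a filtration with weights in $[a,b]$ on a given module is determined by its reduction modulo $N^m$. Second, from a filtered module modulo $N^m$, the Frobenius produces a module modulo $N^{m+1}$. An $F$-gauge identifies its underlying module with the output of the Frobenius, so it lifts uniquely from each level to the next.

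\begin{remark}[Earlier work]
For the cohomology of the Breuil--Kisin twists, the truncation statement is due to Bhatt--Morrow--Scholze \cite[Lem.~7.22]{BMS2}; their bound is \eqref{eq:bound} for $n=1$. Compatibility with filtered colimits was proved for $\mathrm{TC}/p$ in \cite{CMM} and for syntomic cohomology in \cite[\S5]{AMMN}. The analog of Theorem~\ref{thm:existence} for $\mathrm{TC}$ is due to Dundas--Morrow \cite{DM}. Unique lifting by means of a contracting Frobenius goes back to Zink \cite{Zin} and is basic to \cite{Lau,GM}. We do not know of earlier versions of Theorems \ref{thm:fp} and \ref{thm:existence} for $F$-gauges whose weights span an interval of length greater than one.

The idea of shearing belongs to the authors of \cite{BKMVZ}. That paper was not available to us. Our definition of $X^{\sSyn}$ is modeled on \cite[Rem.~1.21]{BMV}, and parts of Section~\ref{sec:sheared} may overlap with their work.
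\end{remark}

\subsection*{Notation and conventions}
We fix a prime $p$. Rings are animated unless they are called discrete. Completions, quotients, tensor products and exterior powers are derived, except where indicated in Section~\ref{sec:sheared}. We write $L_R=L_{R/\ZZ}$, and $Y\otimes A=Y\times\Spec A$ for a stack $Y$. The syntomification of a scheme is that of its $p$-adic completion.

We write $\mathcal{C}^{\simeq}$ for the space of objects of an $\infty$-category $\mathcal{C}$. For two functors $f,g$ with the same source and target, $\Eq(f,g)$ is the $\infty$-category of objects $x$ equipped with an isomorphism $f(x)\simeq g(x)$. Artin stacks are locally geometric higher stacks, as in \cite{TV}. Perfect Artin stacks are defined in the same way, from perfect affine schemes and perfections of smooth maps. As usual, big sites are cut off at a suitable cardinal.

\section{Preliminaries on $F$-gauges}

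In this section we describe the $F$-gauges of bounded weight over a semiperfectoid ring in terms of graded modules.

\subsection{Semiperfectoid charts}

By a \emph{filtered ring} we mean a $\ZZ$-graded $\ZZ[t]$-algebra $B=\bigoplus_iB^i$, with $\deg t=-1$, such that $t:B^{i+1}\to B^i$ is an isomorphism for $i<0$. Thus $B$ is the Rees algebra of a decreasing filtration on $B^0$. We put $\gr^jB=B^j/B^{j+1}$.

A $p$-complete ring is \emph{semiperfectoid} if it receives a map from a perfectoid ring which is surjective on $\pi_0$. A map $R\to R'$ of $p$-complete rings is a \emph{quasisyntomic cover} if $R/p\to R'/p$ is faithfully flat and its cotangent complex has Tor-amplitude in homological degrees $[0,1]$. By adjoining compatible $p$-power roots of all elements, one obtains a quasisyntomic cover of any $R$ whose \v{C}ech nerve is semiperfectoid. As in \cite[Prop.~4.31]{BMS2}, restriction to semiperfectoid rings is therefore an equivalence on quasisyntomic sheaves.

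The stack $R^{\Syn}$ is the coequalizer of two open immersions $j_{\mathrm{dR}},j_{\mathrm{HT}}:R^\Delta\to R^{\Ny}$. We use the following facts about it. For (1) and (2), see \cite[\S5.5]{Bha} and \cite[\S\S6.11--6.12]{GM}. For (3), see \cite[Rem.~5.5.8]{BL}. For (4), see \cite[\S12]{BS}.

\begin{theorem}[Bhatt--Lurie, Bhatt--Scholze]\label{thm:input}
Let $S$ be semiperfectoid, with prism $(\Delta_S,I)$ and Nygaard filtration $N^\bullet$.
\begin{enumerate}
\item The functor $R\mapsto R^{\Ny}$ carries pushouts to fiber products, and quasisyntomic covers to surjections for the flat topology. Hence $R\mapsto\Perf(R^{\Syn}\otimes A)$ is a quasisyntomic sheaf.
\item The $N^i$ are $(p,I)$-complete and form a filtered ring $B(S)=\bigoplus_iN^i$ with $\gr^0B(S)=S$. For the $(p,I)$-adic topology, $S^\Delta=\Spf\Delta_S$ and $S^{\Ny}=\Spf(B(S))/\Gm$. The map $j_{\mathrm{dR}}$ is the locus where $t$ is invertible. The map $j_{\mathrm{HT}}$ is given by the filtered Frobenius, a map of graded $\ZZ[t]$-algebras $\varphi:B(S)\to\bigoplus_{i\in\ZZ}I^i$.
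\item The $S$-module $\gr^jB(S)$ has a natural finite filtration whose graded pieces are shifts of the $p$-completions of the $\wedge^iL_S$, for $0\leq i\leq j$.
\item If $S$ is quasiregular semiperfectoid, then $\Delta_S$ is discrete, the $N^i$ are ideals, and each $\gr^jB(S)$ is $p$-completely flat over $S$. If $O=\ainf/\xi$ is perfectoid, one can identify $\Delta_O$ with $\ainf$ so that $N^i=(\xi^i)$ and $I=(\varphi(\xi))$.
\end{enumerate}
\end{theorem}

We also use that $C\mapsto\wedge^jL_{C/A}$ satisfies faithfully flat descent on $A$-algebras. This is \cite[Th.~3.1]{BMS2}, whose proof applies to animated rings. Since
\begin{equation}\label{eq:forms} H\otimes_R\wedge^jL_R=H\otimes_{R\otimes A}\wedge^jL_{(R\otimes A)/A}, \end{equation}
all elementary functors are quasisyntomic sheaves in $R$.

\subsection{Patching perfect modules}

The next lemma is standard. We include the proof because we need it for noncommutative rings.

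\begin{lemma}\label{lem:patch}
Consider connective associative ring spectra.
\begin{enumerate}
\item If $\Lambda=\Lambda_1\times_{\Lambda_3}\Lambda_2$ and $\pi_0\Lambda_2\to\pi_0\Lambda_3$ is surjective, then
\[ \Perf(\Lambda)\xrightarrow{\sim}\Perf(\Lambda_1)\times_{\Perf(\Lambda_3)}\Perf(\Lambda_2). \]
\item If $\Lambda=\varprojlim_\nu\Lambda_\nu$ and each $\pi_0\Lambda_{\nu+1}\to\pi_0\Lambda_\nu$ is surjective with nilpotent kernel, then $\Perf(\Lambda)\xrightarrow{\sim}\varprojlim_\nu\Perf(\Lambda_\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the target category and $P\in\mathcal{C}$ the image of $\Lambda$. As $\End(P)=\Lambda$, it suffices to show that $P$ generates $\mathcal{C}$ as a thick subcategory. The components of an object of $\mathcal{C}$ have uniformly bounded Tor-amplitude. In (2), this follows from Nakayama's lemma, applied to the components and to their duals. Call an object connective if its components are. We claim:
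\begin{enumerate}
\item[(i)] Every connective $M$ receives a map from some $P^{\oplus r}$ which is surjective on $\pi_0$ of each component.
\item[(ii)] If the components of $M$ are finite projective and $M'$ is connective, then the spectrum $\Hom(M,M')$ is connective.
\end{enumerate}
Grant this. Let $M$ have Tor-amplitude in homological degrees $[0,e]$, and let $M'$ be the fiber of a map as in (i). If $e>0$, then $M'$ has amplitude in $[0,e-1]$ and we conclude by induction. If $e=0$, then $M\to M'[1]$ vanishes by (ii), so $M$ is a summand of $P^{\oplus r}$.

In case (1), $\Hom(P,M)=M_1\times_{M_3}M_2$, and $M_2\to M_3$ has connective fiber. So $\pi_0\Hom(P,M)$ surjects onto $\pi_0M_1$, and its image in $\pi_0M_2$ contains the kernel of $\pi_0M_2\to\pi_0M_3$. The image of $\pi_0M_1$ generates $\pi_0M_3$ over $\pi_0\Lambda_2$. Hence the image of $\pi_0\Hom(P,M)$ generates $\pi_0M_2$, and (i) follows by finite generation. In (ii), $\Hom(M,M')$ is a fiber product of connective spectra in which one map is surjective on $\pi_0$.

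In case (2), both $\Hom(P,M)$ and the spectrum in (ii) are limits of towers of connective spectra whose maps are surjective on $\pi_0$. This gives (ii). It also lets us lift generators of $\pi_0M_1$ to $\Hom(P,M)$, and these generate every $\pi_0M_\nu$ by nilpotence.
\end{proof}

\subsection{Weights}

From now on we fix an interval $[a,b]$ of length $h$.

\begin{definition}
Let $B$ be a $\ZZ$-graded ring, and let $B\langle i\rangle$ be the free graded module on a generator of degree $i$. We let $\Perf_{[a,b]}(B)$ be the thick subcategory of graded $B$-modules generated by the $B\langle i\rangle$ with $a\leq i\leq b$. Thus
\[ \Perf_{[a,b]}(B)=\Perf(\Lambda(B)),\qquad \Lambda(B)=\End\Big(\bigoplus_{i=a}^bB\langle i\rangle\Big)=\bigoplus_{a\leq i,j\leq b}B^{i-j}. \]
\end{definition}

The connective ring spectrum $\Lambda(B)$ involves only the $B^i$ with $|i|\leq h$. In particular, a map of graded rings which is an isomorphism in these degrees induces an equivalence on $\Perf_{[a,b]}$.

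\begin{lemma}\label{lem:weights}
Let $B\to C$ be a map of graded rings, surjective on $\pi_0$, with $C$ concentrated in degree zero. Assume that the kernel of $\pi_0B^0\to\pi_0C$ consists of nilpotent elements. A perfect graded $B$-module $E$ lies in $\Perf_{[a,b]}(B)$ if and only if $E\otimes_BC$ is concentrated in the degrees $[a,b]$. It is finite projective if and only if $E\otimes_BC$ is.
\end{lemma}

\begin{proof}
Let $x$ be a homogeneous element of $\ker(\pi_0B\to\pi_0C)$, and let $\mathfrak{m}$ be a maximal graded ideal. If $x\notin\mathfrak{m}$, then $1-xy\in\mathfrak{m}$ for some $y$ of the opposite degree. This is impossible because $xy$ is nilpotent. So the graded Nakayama lemma holds for $B\to C$. In particular, a perfect graded module is connective if its base change is.

Suppose that $E\otimes_BC$ is concentrated in the degrees $[a,b]$, with Tor-amplitude in $[0,e]$. Lifting homogeneous generators gives a map $P\to E$, surjective on $\pi_0$, where $P$ is a finite sum of modules $B\langle i\rangle$ with $i\in[a,b]$. If $e>0$, we apply induction to its fiber $E'$. If $e=0$, then $E^\vee$ is connective, so $E\to E'[1]$ vanishes and $E$ is a summand of $P$. The converse implications are clear.
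\end{proof}

Let $S$ be semiperfectoid, and let $A$ be either a $\ZZ/p^n$-algebra or $\ZZ_p$. Let $B=B(S,A)$ be the degreewise $(p,I)$-completion of $B(S)\otimes A$, and put $B'=\bigoplus_{i\in\ZZ}I^i\otimes_{\Delta_S}B^0$. The Frobenius extends $A$-linearly to $\varphi:B\to B'$. Graded modules over $B[1/t]$, and over $B'$, are both equivalent to $B^0$-modules. Base change to these two rings defines functors
\[ \tau,\sigma:\Perf_{[a,b]}(B)\longrightarrow\Perf(B^0). \]

The Hodge complex of an $F$-gauge on $S$ is its base change along the graded map $B\to\gr^0B$. Over a general ring it is defined by descent. It is concentrated in finitely many degrees, and we write $\Perf_{[a,b]}(R^{\Syn}\otimes A)$ for the $F$-gauges for which these lie in $[a,b]$. The sign convention for weights will play no role.

\begin{proposition}\label{prop:chart}
Naturally in $S$ and $A$, we have $\Perf_{[a,b]}(S^{\Syn}\otimes A)\simeq\Eq(\tau,\sigma)$.
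\end{proposition}

\begin{proof}
By Theorem~\ref{thm:input}(2), a perfect complex on $S^{\Ny}\otimes A$ is a compatible system of perfect graded modules over the rings $B/(p^\nu,I^\nu)$. If $x\in\pi_0\Delta_S$ comes from $N^1$, then $x^p\equiv\varphi(x)\equiv0$ modulo $(p,I)$. So Lemma~\ref{lem:weights} applies to the reduction of $B\to\gr^0B$ modulo $(p^\nu,I^\nu)$. The systems with weights in $[a,b]$ therefore form the category $\varprojlim_\nu\Perf_{[a,b]}(B/(p^\nu,I^\nu))$. This is $\Perf_{[a,b]}(B)$ by Lemma~\ref{lem:patch}(2). In the same way, $\Perf(S^\Delta\otimes A)=\Perf(B^0)$.
\end{proof}

\section{Truncating the Nygaard filtration}

This section proves that $F$-gauges of bounded weight modulo $p^n$ are determined at a finite level of the Nygaard filtration. We then deduce the structure theorem.

\subsection{Truncated Rees algebras}

\begin{construction}\label{cons:trunc}
Let $B$ be a filtered ring and $m\geq1$. There is a natural filtered $B$-algebra $B_m$ with
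\[ B_m^i=B^i/B^m\quad(i\leq m),\qquad B_m^i=0\quad(i\geq m). \]
To define it, suppose first that $B$ is a polynomial algebra over $\ZZ[t]$ on generators of nonnegative degree. Then $B_m$ is the ordinary quotient by the ideal generated by the elements of degree $\geq m$. In general we extend by sifted colimits.

Put $C=\gr^0B$, so that $B_1=C[t]$. In the polynomial case, $B_{m+1}\to B_m$ is a square-zero extension by the $B_1$-module $U_m=\gr^mB\otimes_CB_1\langle m\rangle$. Extending by sifted colimits again, we obtain for every $B$ a natural identification
\begin{equation}\label{eq:sqzero} B_{m+1}=B_m\times_{B_1\oplus U_m[1]}B_1. \end{equation}
\end{construction}

We abbreviate
\[ \cG=\Perf_{[a,b]}(B),\quad \cP=\Perf(B^0),\quad \cG_m=\Perf_{[a,b]}(B_m),\quad \cP_m=\Perf(B_m^0). \]
Inverting $t$ gives compatible functors $\tau:\cG\to\cP$ and $\tau_m:\cG_m\to\cP_m$.

\begin{lemma}\label{lem:cartesian}
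For any filtered ring $B$ and any $m>h$, we have
\[ \cG\xrightarrow{\sim}\cG_m\times_{\cP_m}\cP,\qquad \cG_{m+1}\xrightarrow{\sim}\cG_m\times_{\cP_m}\cP_{m+1}. \]
\end{lemma}

\begin{proof}
In each degree $i\leq m$, the fibers of $B\to B_m$ and of $B[1/t]\to B_m[1/t]$ are compatibly identified with $B^m$. Hence
\[ \Lambda(B)=\Lambda(B_m)\times_{\Lambda(B_m[1/t])}\Lambda(B[1/t]). \]
The map $\Lambda(B[1/t])\to\Lambda(B_m[1/t])$ is surjective on $\pi_0$, so Lemma~\ref{lem:patch}(1) gives the first claim. The second is the first applied to $B_{m+1}$.
\end{proof}

We will use such squares through the following formal observation.

\begin{lemma}\label{lem:formal}
Consider a Cartesian square of $\infty$-categories
\[
\begin{array}{ccc}
\mathcal{C}&\xrightarrow{\ \tau\ }&\mathcal{D}\\
{\scriptstyle r}\big\downarrow&&\big\downarrow{\scriptstyle q}\\
\mathcal{C}'&\xrightarrow{\ \tau'\ }&\mathcal{D}'
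\end{array}
\]
and any functor $s:\mathcal{C}'\to\mathcal{D}$. Then $r$ induces an equivalence $\Eq(\tau,sr)\xrightarrow{\sim}\Eq(\tau',qs)$.
\end{lemma}

\begin{proof}
The source consists of objects $x\in\mathcal{C}'$ and $y\in\mathcal{D}$ with isomorphisms $\tau'x\simeq qy$ and $y\simeq sx$. Forgetting $y$ together with the second isomorphism is an equivalence onto the target.
\end{proof}

\subsection{The Frobenius on truncations}

Now let $S$ be semiperfectoid, $A$ a $\ZZ/p^n$-algebra, and $B=B(S,A)$. Let $m_0$ be the least integer satisfying \eqref{eq:bound}; note that $m_0>h$.

The Frobenius does not give a map from $B_m$ to any reduction of $B'$ modulo a power of $I$. It nevertheless gives a functor on modules of bounded weight.

\begin{construction}\label{cons:rho}
Let $m>h$. The degree $i$ part of $B/t^{m-h}$ is $B^i/B^{i+m-h}$. So $B/t^{m-h}\to B_m/t^{m-h}$ is an isomorphism in degrees $i\leq h$. Graded modules over $B'/t^{m-h}$ are the same as modules over $B^0/I^{m-h}$. We define
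\[ \rho_m:\cG_m\longrightarrow\Perf_{[a,b]}(B_m/t^{m-h})\xleftarrow{\sim}\Perf_{[a,b]}(B/t^{m-h})\xrightarrow{\varphi^*}\Perf(B^0/I^{m-h}). \]
As $m$ varies, the $\rho_m$ form a map of towers. It is compatible with $\sigma:\cG\to\cP$ and natural in $(S,A)$.
\end{construction}

\begin{lemma}\label{lem:contract}
There is a map of towers of $\Delta_S$-algebras
\[ \{\Delta_S/I^{m-h}\}_{m\geq m_0}\longrightarrow\{\Delta_S/N^{m+1}\otimes\ZZ/p^n\}_{m\geq m_0}, \]
natural in the semiperfectoid ring $S$.
\end{lemma}

\begin{proof}
Let $D(S)$ be the space of such maps. Since $I$ is compatible with base change, $D$ is a functor of $S$, and we need a point of $D(S)$ natural in $S$. The space $D(S)$ is a limit, over pairs $m'\geq m\geq m_0$, of the spaces of nullhomotopies of the tautological section of
\[ I^{h-m'}\otimes_{\Delta_S}\Delta_S/N^{m+1}\otimes\ZZ/p^n. \]
These modules are quasisyntomic sheaves in $S$, by Theorem~\ref{thm:input}(3) and flat descent. So $D$ is a sheaf.

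Let $O^\bullet$ be the \v{C}ech nerve of $\ZZ_p\to O=\ZZ_p[p^{1/p^\infty}]^\wedge_p$. There is a natural map
\[ \Tot D(O^\bullet)\longrightarrow\Tot D(S\widehat{\otimes}O^\bullet)=D(S), \]
so it suffices to show that every $D(O^q)$ is contractible. The ring $O^q$ is $p$-torsionfree and quasiregular semiperfectoid. By Theorem~\ref{thm:input}(4), the modules displayed above are discrete for $S=O^q$. We therefore only need the inclusion $I^{m-h}\subset(p^n)+N^{m+1}$, and it suffices to check this for $O$. There $I$ is generated by $\xi^p+p\delta(\xi)$, so
\[ I^{m-h}\subset(p^n,\ \xi^{p(m-h-n+1)}). \]
The inequality $p(m-h-n+1)\geq m+1$ is exactly \eqref{eq:bound}.
\end{proof}

In particular, $I$ is nilpotent in $\pi_0(\Delta_S/N^m\otimes A)$. So the completion does not affect the truncations: $B_m=B(S)_m\otimes A$. The lemma gives a map of towers of $B^0$-algebras $B^0/I^{m-h}\to B^0_{m+1}$. Composing with $\rho_m$, we obtain a map of towers
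\[ s_m:\cG_m\longrightarrow\cP_{m+1},\qquad m\geq m_0. \]
Let $\sigma_m:\cG_m\to\cP_m$ be the composite of $s_m$ with the transition map.

\begin{theorem}[Truncation]\label{thm:trunc}
For every $m\geq m_0$, reduction along $B\to B_m$ is an equivalence
\[ \Perf_{[a,b]}(S^{\Syn}\otimes A)\xrightarrow{\sim}\Eq(\tau_m,\sigma_m:\cG_m\rightrightarrows\cP_m), \]
natural in $S$ and $A$.
\end{theorem}

\begin{proof}
Since the $s_m$ form a map of towers, $\sigma_{m+1}$ is the composite of $\cG_{m+1}\to\cG_m$ with $s_m$. Apply Lemma~\ref{lem:formal} to the second square of Lemma~\ref{lem:cartesian}, with $s=s_m$. It shows that the transition map $\Eq(\tau_{m+1},\sigma_{m+1})\to\Eq(\tau_m,\sigma_m)$ is an equivalence.

It remains to identify the limit of this tower. Put $\widehat{\cG}=\varprojlim\cG_m$ and $\widehat{\cP}=\varprojlim\cP_m$. Passing to the limit in the first square of Lemma~\ref{lem:cartesian} gives $\cG=\widehat{\cG}\times_{\widehat{\cP}}\cP$. As $B^0$ is $I$-complete, Lemma~\ref{lem:patch}(2) gives $\cP=\varprojlim_m\Perf(B^0/I^{m-h})$. So the $\rho_m$ define a functor $s:\widehat{\cG}\to\cP$. Its composite with $\cG\to\widehat{\cG}$ is $\sigma$, and its composite with $\cP\to\widehat{\cP}$ is $\varprojlim\sigma_m$. A second application of Lemma~\ref{lem:formal} gives
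\[ \Eq(\tau,\sigma)\xrightarrow{\sim}\varprojlim_m\Eq(\tau_m,\sigma_m). \]
We conclude by Proposition~\ref{prop:chart}.
\end{proof}

\begin{remark}
The proof makes no assumption on the map from $\Delta_S$ to its Nygaard completion. This is why it applies to arbitrary rings.
\end{remark}

\subsection{D\'evissage to differential forms}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The functor in the theorem and all elementary functors are quasisyntomic sheaves in $R$. We may therefore restrict all functors to semiperfectoid rings $S$. An equalizer is a finite limit, so by Theorem~\ref{thm:trunc} it suffices to show that $\cG_m^\simeq$ and $\cP_m^\simeq$ are elementary of order $<m$ for all $m\geq1$. Put $C=S\otimes A$.

\emph{Step 1: The graded pieces.}
For an $S$-module $M(S)$ depending functorially on $S$, let $\bV_M$ be the functor of pairs $(H,x)$ with $H\in\bP$ and $x\in\Omega^\infty(H\otimes_SM(S))$. Shifting $H$ gives $\bV_{M[1]}\simeq\bV_M$. A natural fiber sequence $M'\to M\to M''$ gives
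\[ \bV_M=\bV_{M''}\times_{\bV_{M'[1]}}\bP, \]
where $\bP$ maps by the zero section. By Theorem~\ref{thm:input}(3), $\bV_{\gr^j}$ is elementary of order $<j+1$, where $\gr^j(S)=\gr^jB(S)$.

\emph{Step 2: The case $m=1$.}
We have $\cP_1^\simeq=\bP$. An object of $\cG_1=\Perf_{[a,b]}(C[t])$ is a chain $H_b\to H_{b-1}\to\dots\to H_a$ of perfect $C$-modules. The space of arrows $H\to H'$ is the pullback of $\bV_0\to\bP$ along $(H,H')\mapsto H^\vee\otimes_CH'$. So $\cG_1^\simeq$ is elementary of order $<1$.

\emph{Step 3: Induction.}
By \eqref{eq:sqzero} and Lemma~\ref{lem:patch}(1),
\begin{equation}\label{eq:induct} \cG_{m+1}^\simeq=\cG_m^\simeq\times_{\mathcal{T}_m}\cG_1^\simeq,\qquad \mathcal{T}_m=\Perf_{[a,b]}(B_1\oplus U_m[1])^\simeq. \end{equation}
Apply the same lemma to $B_1\oplus U_m[1]=B_1\times_{B_1\oplus U_m[2]}B_1$. It identifies a point of $\mathcal{T}_m$ with an object $E\in\cG_1$ and an automorphism of $E\otimes_{B_1}(B_1\oplus U_m[2])$ lifting the identity. Such an automorphism is a map $E\to E\otimes_{B_1}U_m[2]$, that is, a point of
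\[ H(E)\otimes_S\gr^m(S),\qquad H(E)=\Hom_{C[t]}(E,E\langle m\rangle)[2]. \]
Here $H(E)$ is a perfect $C$-module whose formation commutes with base change, as one checks on the generators $C[t]\langle i\rangle$. Thus $\mathcal{T}_m=\cG_1^\simeq\times_{\bP}\bV_{\gr^m}$. By Step~1 and induction, $\cG_{m+1}^\simeq$ is elementary of order $<m+1$.

The same argument applies to $\cP_{m+1}^\simeq$, using the degree zero part of \eqref{eq:sqzero} and $H(E)=\End_C(E)[2]$.
\end{proof}

\section{Finite presentation and algebraicity}

We now prove Theorems \ref{thm:fp}, \ref{thm:existence} and \ref{thm:alg}. Each concerns a property of functors which is stable under finite limits, so the structure theorem reduces it to the functors $\bP$ and $\bV_j$.

Two remarks will be used throughout. First, an exact functor of stable $\infty$-categories is an equivalence once it is one on spaces of objects. Indeed, $\Map(E,E')$ is naturally a retract of $\mathrm{Aut}(E\oplus E')$. Second, all of our functors extend to $p$-adic formal schemes $X$ by Zariski descent, compatibly with limits. By \eqref{eq:forms}, a point of $\bV_j(X,A)$ is a perfect complex $H$ on $Y=X\otimes A$ together with a point of $R\Gamma(Y,H\otimes\wedge^jL_{Y/A})$.

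\subsection{Filtered colimits}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
Let $R$ be the $p$-completed filtered colimit of rings $R_\alpha$. Then $R\otimes\ZZ/p^n=\varinjlim R_\alpha\otimes\ZZ/p^n$. Perfect modules and the exterior powers of the cotangent complex commute with filtered colimits of rings. By \eqref{eq:forms}, so do $\bP(-,\ZZ/p^n)$ and $\bV_j(-,\ZZ/p^n)$. Filtered colimits of spaces commute with finite limits, so the same holds for every elementary functor. Now apply Theorem~\ref{thm:structure} and take the union over all intervals $[a,b]$.
\end{proof}

By Lemma~\ref{lem:weights}, an $F$-gauge is a vector bundle if and only if its Hodge complex is. So Theorem~\ref{thm:fp} also holds for vector bundles.

\subsection{Algebraization of formal $F$-gauges}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
It suffices to work modulo $p^n$ and then pass to the limit over $n$. Weights do not change under nilpotent thickenings, so every compatible system of $F$-gauges on the $X_\nu$ has weights in a single interval. By Theorem~\ref{thm:structure}, it suffices to prove the analogous statement for $\bP$ and $\bV_j$.

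Put $Y=X\otimes\ZZ/p^n$ and $Y_\nu=X_\nu\otimes\ZZ/p^n$. In this proof, $L_Y$ and $L_{Y_\nu}$ are taken over $\ZZ/p^n$. Choose generators $x_1,\dots,x_r$ of $J$. As $X$ is noetherian, over each affine open the system $\{X_\nu\}$ is ind-isomorphic to the system of derived schemes
\begin{equation}\label{eq:koszul} X\otimes_{\ZZ[x_1,\dots,x_r]}\ZZ[x_1,\dots,x_r]/(x_1^\nu,\dots,x_r^\nu). \end{equation}
Thus the $Y_\nu$ present the formal completion of $Y$ along $J$. The claim for $\bP$ is then the existence theorem for perfect complexes on the proper derived $R$-scheme $Y$ \cite[\S8.5]{SAG}.

For $\bV_j$, fix $H\in\Perf(Y)$. We show that both maps
\[ R\Gamma(Y,H\otimes\wedge^jL_Y)\to\varprojlim_\nu R\Gamma(Y_\nu,H\otimes\wedge^jL_Y|_{Y_\nu})\to\varprojlim_\nu R\Gamma(Y_\nu,H\otimes\wedge^jL_{Y_\nu}) \]
are isomorphisms.

The first map is $J$-completion. By properness, it is an isomorphism if $L_Y$ is almost perfect. This can be checked on $\overline{Y}=X\otimes\FF_p$. The Frobenius of the noetherian derived scheme $\overline{Y}$ is finite, so its relative cotangent complex is almost perfect. The Frobenius induces zero on $L_{\overline{Y}/\FF_p}$. By the transitivity triangle, $L_{\overline{Y}/\FF_p}$ is a retract of that relative cotangent complex, and hence is almost perfect.

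For the second map we may work on an affine open and replace the $X_\nu$ by \eqref{eq:koszul}. The tower of cones has a finite filtration with graded pieces
\[ H\otimes\wedge^{j-i}L_Y\otimes\wedge^iL_{Y_\nu/Y},\qquad 0<i\leq j. \]
The complex $L_{Y_\nu/Y}[-1]$ is pulled back from the conormal module of $(x_1^\nu,\dots,x_r^\nu)$. On these conormal modules, the transition map from level $2\nu$ to level $\nu$ is zero. So the tower of cones is pro-zero.
\end{proof}

\begin{corollary}[Artin approximation]
Let $(R,\mathfrak{m})$ be an excellent henselian local ring whose residue field has characteristic $p$ and a finite $p$-basis. Let $(E_\nu)$ be a compatible system of $F$-gauges modulo $p^n$ over the discrete rings $R/\mathfrak{m}^\nu$. For each $c$, there is an $F$-gauge modulo $p^n$ over $R$ whose restriction to $R/\mathfrak{m}^c$ is isomorphic to $E_c$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:existence}, the system comes from the completion $\widehat{R}$. By Popescu's theorem and Theorem~\ref{thm:fp}, it then comes from a smooth $R$-algebra $R'$ mapping to $\widehat{R}$. As $R$ is henselian, the map $R'\to R/\mathfrak{m}^c$ lifts to a map $R'\to R$.
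\end{proof}

\subsection{Algebraicity}

For a perfect complex $G$ on a stack, the \emph{linear stack} of $G$ is the functor of points of $G$. It is a relative Artin stack of finite presentation.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For a $W_n(k)$-algebra $A$, put $X_A=X\otimes_{W(k)}A$. The map $X_A\to\Spec A$ is proper, almost of finite presentation and of finite Tor-amplitude. So its pushforward preserves perfect complexes and commutes with base change.

Let $\mathcal{Y}(A)=\Perf(X_A)^\simeq$. It is well known that $\mathcal{Y}$ is an Artin stack locally of finite presentation, by the Artin--Lurie criterion \cite[Th.~7.1.6]{DAG}. Indeed, it is an \'etale sheaf which is nilcomplete, cohesive and compatible with filtered colimits. It is integrable by the existence theorem for perfect complexes. Its tangent complex at $H$ is the perfect complex $R\Gamma(X_A,H^\vee\otimes H)[1]$. Bounding the Tor-amplitude of this complex gives an open cover on which the criterion's truncatedness condition holds.

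Since $L_{X/W(k)}$ is perfect, so is $R\Gamma(X_A,H\otimes\wedge^jL_{X/W(k)})$. Let $\mathcal{Y}_j\to\mathcal{Y}$ be its linear stack.

\emph{Proof of (1).}
For $k=\FF_p$ we have $\bP(X,-)=\mathcal{Y}$ and $\bV_j(X,-)=\mathcal{Y}_j$. Artin stacks locally of finite presentation are closed under finite limits. By Theorem~\ref{thm:structure}, the $F$-gauges with weights in $[a,b]$ form such a stack $\mathcal{M}_{[a,b]}$. The condition on the weights is open because $X$ is proper. Taking the union over $[a,b]$ proves the first assertion.

Call a map \emph{strongly quasi-compact} if it and all of its iterated diagonals are quasi-compact. This class is stable under composition, base change and passage to diagonals. It contains linear stacks, and hence their zero sections. It also contains the diagonal of $\mathcal{Y}$, whose fibers over noetherian rings are open in linear stacks.

Regard $\cG_m^\simeq$ and $\cP_m^\simeq$ as functors of $A$, by evaluating the corresponding sheaves on $X$. By \eqref{eq:induct}, each transition map in these two towers is a base change of the zero section of a linear stack. So $\cG_m^\simeq\to\cG_1^\simeq$ and the diagonal of $\cP_m^\simeq$ are strongly quasi-compact. By Theorem~\ref{thm:trunc}, $\mathcal{M}_{[a,b]}\to\cG_m^\simeq$ is a base change of this diagonal for $m\geq m_0$. Finally, the map sending a chain $H_b\to\dots\to H_a$ to its associated graded is a composite of linear stacks, which record the extension classes. The composite of these maps is the Hodge complex. This proves the second assertion.

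\emph{Proof of (2).}
For a perfect $k$-algebra $k'$, the cotangent complex of $W_n(k')$ over $\ZZ/p^n$ vanishes. So the values of $\bP$ and $\bV_j$ on $(X\otimes_{W(k)}W(k'),\ZZ/p^n)$ are $\mathcal{Y}(W_n(k'))$ and $\mathcal{Y}_j(W_n(k'))$. Let $\mathcal{Z}$ be $\mathcal{Y}$ or $\mathcal{Y}_j$. For $1\leq i<n$, the square-zero extension $W_{i+1}(k')\to W_i(k')$ gives
\[ \mathcal{Z}(W_{i+1}(k'))=\mathcal{Z}(W_i(k'))\times_{\mathcal{Z}(k'\oplus k'[1])}\mathcal{Z}(k'). \]
The functor $k'\mapsto\mathcal{Z}(k'\oplus k'[1])$ is the linear stack of the shifted tangent complex over the special fiber of $\mathcal{Z}$. By induction on $i$, the functor $k'\mapsto\mathcal{Z}(W_n(k'))$ is a perfect Artin stack, locally perfectly of finite presentation. We conclude by Theorem~\ref{thm:structure}, as in (1).
\end{proof}

\section{The sheared syntomification}\label{sec:sheared}

In this last section we prove Theorem~\ref{thm:sheared}. Test rings $T$ are now discrete and \emph{nilperfect}, meaning that $T_{\red}$ is a perfect $\FF_p$-algebra. Sheaves are taken for the fpqc topology. Every discrete $p$-nilpotent ring has a flat cover whose \v{C}ech nerve is semiperfect modulo $p$. So restricting a $p$-nilpotent scheme, or its quotient by $\Gm$, to nilperfect test rings does not change its perfect complexes.

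\subsection{Definition}

For an affine $W$-module scheme $M$, the Teichm\"uller action grades the functions on $M$. Let $\hat{M}\subset M$ be the subfunctor of points at which all functions of sufficiently large weight vanish \cite[\S2.1]{BMV}. It is a submodule containing $\hw\cdot M$, and its formation commutes with finite limits. For $M=\gas=\ker(F:W\to W)$ one gets $\gahs$, whose points have only finitely many nonzero divided powers.

Put $M_Q=M/\hat{M}$, $Q=W/\hw$, $\qperf=\varprojlim_FQ$ and $\gabar(T)=T_{\red}$. By definition, $\sW=W\times_Q\qperf$. We need the following results of \cite{BMV}.
\begin{enumerate}
\item[(S1)] The map of sheaves $F:\hw\to\hw$ is surjective (Prop.~2.30).
\item[(S2)] A section of $Q$ is killed by $p$ if and only if it is killed by $F$. The cokernel of $p$ on the sheaf $Q$ is $\gabar$ (Props.~3.22 and 3.26).
\item[(S3)] The sheaf $\qperf$ is $p$-torsionfree, and $\qperf/p=\gabar$ (Rem.~3.28 and Prop.~3.30).
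\item[(S4)] The maps of sheaves $F:\sW\to\sW$ and $\varprojlim_FW\to\sW$ are surjective (Props.~3.41 and 3.42).
\end{enumerate}
Recall also that $\varprojlim_FW(T)=W(T^\flat)$, where $T^\flat=\varprojlim_\varphi T/pT$ \cite[Lem.~3.2]{BMS1}.

A point of $\ZZ_p^{\Ny}(T)$ is a filtered Cartier--Witt divisor $d:M\to W$ over $T$ \cite[\S5.3]{Bha}. This is a quasi-ideal, and its image lies in the kernel of $W\to\gabar$. Its cone is a ring stack $\cR=W/M$. A point of $X^{\Ny}(T)$ above it is a point of $X(\cR(T))$.

\begin{definition}\label{def:sheared}
A \emph{shearing} of $d:M\to W$ is a section $y\in M_Q(T)$ with $d(y)=p$ in $Q(T)$. Given $y$, we put
\[ \sM=\{(z,c)\in M\times\qperf: z=cy\text{ in }M_Q\}. \]
This is a quasi-ideal in $\sW$ via $(z,c)\mapsto(d(z),pc)$. Let $\sR=\sW/\sM$ be its cone. A point of $X^{s\Ny}(T)$ is a triple $(M,d,y)$ together with a point of $X(\sR(T))$. We define $X^{s\Delta}$ in the same way, using Cartier--Witt divisors.
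\end{definition}

For a Cartier--Witt divisor, a shearing is an isomorphism with $p:Q\to Q$ after base change to $Q$. This is the notion of \cite[Rem.~1.21]{BMV}.

Let $\cQ=Q/M_Q$. By (S3), a shearing $y$ defines a section $s_y:\gabar=\qperf/p\to\cQ$ of the projection $\cQ\to\gabar$. The maps $W\to Q$ and $M\to M_Q$ are surjective, so taking cones gives
\begin{equation}\label{eq:sR} \sR=\cR\times_{\cQ}\gabar. \end{equation}
In particular, $\sR(T)$ is $p$-nilpotent, as $\cR(T)$ is. A section of $\sR$ is a unit as soon as its image in $T_{\red}$ is, because it lifts locally to $W(T^\flat)$ by (S4). Hence open covers of $X$ induce open covers of $X^{s\Ny}$.

\begin{construction}\label{cons:glue}
The map $j_{\mathrm{HT}}$ regards a Cartier--Witt divisor $M'\to W$ as a filtered one, so it lifts tautologically to $X^{s\Delta}\to X^{s\Ny}$.

The map $j_{\mathrm{dR}}$ sends $M'$ to $M=W\times_{F,W}M'$. By (S1), $M_Q=Q\times_{F,Q}M'_Q$. So $y'\mapsto(p,y')$ is a bijection between the shearings of $M'$ and those of $M$. As $F$ is bijective on $\qperf$, we get $\sM=\sW\times_{F,\sW}\sM'$. By (S4), $F$ then induces an isomorphism $\sW/\sM\simeq\sW/\sM'$.

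Thus the pullbacks of both $j_{\mathrm{dR}}$ and $j_{\mathrm{HT}}$ along $X^{s\Ny}\to X^{\Ny}$ are identified with $X^{s\Delta}$. We define $X^{\sSyn}$ as the coequalizer of the resulting maps $X^{s\Delta}\rightrightarrows X^{s\Ny}$. It maps naturally to $X^{\Syn}$.
\end{construction}

\subsection{Perfectoid rings}

\begin{construction}[Recollections on $O^{\Ny}$]\label{cons:ON}
Let $O=\ainf/\xi$ be perfectoid. Multiplying by a unit, we arrange that $\xi=p+[\pi]\epsilon$, with $\pi\in O^\flat$ and $\epsilon\in\ainf^\times$. We have $B(O)=\ainf[u,t]/(ut-\xi)$, with $\deg u=1$.

A $T$-point of $\Spf B(O)$ induces a $\delta$-map $\ainf\to W(T)$. By \cite[\S5.5]{Bha}, the associated filtered Cartier--Witt divisor is
\begin{equation}\label{eq:M} M=(\gas\times W)/\{(uw,-w):w\in\gas\},\qquad d(v,w)=tv+\xi w. \end{equation}
The map $O\to\cR(T)$ is defined by the element $e=(0,1)$, which satisfies $d(e)=\xi$. For the $\Gm$-action, $v$ has degree $1$ and the components of $w$ have degree $0$.

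Since $\ainf$ is a perfect $\delta$-ring, its map to $W(T)$ lifts to $\varprojlim_FW(T)$, and hence to $\sW(T)$. If $x\in O^\flat$ and $[x]$ is nilpotent in $T$, then $[x]$ maps to zero in $\qperf(T)$. This applies to $\pi$, so $\xi$ maps to $p$ in $\qperf(T)$. Thus $e$ defines a shearing, and $(e,1)\in\sM(T)$ defines a map $O\to\sR(T)$. This lifts the given point to $O^{s\Ny}(T)$.
\end{construction}

\begin{proposition}\label{prop:perfectoid}
For $O$ perfectoid and $T$ nilperfect, $O^{s\Ny}(T)\xrightarrow{\sim}O^{\Ny}(T)$.
\end{proposition}

\begin{proof}
We work Zariski locally on $T$ and fix a point as in Construction~\ref{cons:ON}. As it admits a shearing, $\pi_0\cQ=\gabar$ by (S2). So the $1$-truncated ring stack $\cQ$ is a square-zero extension of $\gabar$. Consequently, $\cQ(T)\to T_{\red}$ has the unique lifting property with respect to ring maps whose cotangent complex vanishes.

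Let $\kappa=(O/pO)_{\red}$, a perfect ring, so that $L_{\kappa/\FF_p}=0$. Since $\xi$ maps to $p$ in $W(\kappa)$, we have $\kappa=W(\kappa)\otimes_{\ainf}O$. Hence also $L_{\kappa/O}=L_{\kappa/O^\flat}=0$.

Let $g:O\to\cQ(T)$ be the map given by our point. Its projection to $T_{\red}$ factors through a map $\bar{g}:\kappa\to T_{\red}$. By \eqref{eq:sR}, a lift of the point to $O^{s\Ny}(T)$ is a shearing $y$ together with a homotopy between $g$ and the restriction of $s_y\bar{g}$ to $O$. A shearing is the same as a ring map $\FF_p\to\cQ(T)$. Since $L_{\kappa/\FF_p}=0$, the assignment $y\mapsto s_y\bar{g}$ identifies shearings with lifts of $\bar{g}$ to $\cQ(T)$. The space of lifts of our point is therefore the space of $O$-algebra lifts of $\bar{g}$ to $\cQ(T)$. It is contractible because $L_{\kappa/O}=0$.
\end{proof}

\begin{corollary}\label{cor:covers}
Let $R'$ be obtained from a $p$-complete ring $R$ by freely adjoining compatible $p$-power roots of finitely many elements and $p$-completing. Then $R'^{\,s\Ny}\to R^{s\Ny}$ is surjective for the flat topology.
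\end{corollary}

\begin{proof}
Fix $(M,d,y)$ over $T$ and finitely many sections of $\sR(T)$. We must show that they acquire compatible $p$-power roots on a flat cover of $T$. After a cover, $y$ lifts to some $z\in M(T)$. By (S4), we may also assume that the given sections lift to $W(T^\flat)$, and that $(d(z),p)\in\sW(T)$ lifts to an element $\xi\in W(T^\flat)$.

The image of $\xi$ in $W(T_{\red})$ is $p$. So $\xi=[\pi]+p\epsilon$, where $\epsilon$ is a unit and $\pi$ maps to zero in $T_{\red}$. Each term of the tower defining $T^\flat$ is killed by a power of $\pi$, so $T^\flat$ is $\pi$-complete. Hence $O=W(T^\flat)/\xi$ is perfectoid. The element $(z,1)\in\sM(T)$ defines a map $O\to\sR(T)$ whose image contains the given sections.

By Andr\'e's lemma \cite[Th.~7.14]{BS}, there is a $p$-completely faithfully flat map of perfectoid rings $O\to O'$ such that every element of $O'$ has compatible $p$-power roots. The map $O'^{\,\Ny}\to O^{\Ny}$ is a flat cover, being a base change of $\Spf\ainf(O')\to\Spf\ainf(O)$. By Proposition~\ref{prop:perfectoid}, our point of $O^{s\Ny}$ lifts to $O'^{\,s\Ny}$ on a flat cover of $T$. This provides the roots.
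\end{proof}

\subsection{Shearing and Nygaard completion}

Call a quasiregular semiperfectoid ring $S$ \emph{regular} if it is the derived quotient $O/(f_1,\dots,f_r)$ of a perfectoid ring by finitely many elements. For such $S$, the graded ring $B=B(S)$ is discrete. In this subsection, quotients of $B$ by ideals are the ordinary ones.

\begin{proposition}\label{prop:shearedchart}
Let $S$ be regular semiperfectoid. There are graded ideals $\mathfrak{a}_1\supset\mathfrak{a}_2\supset\cdots$ of $B$, with $\mathfrak{a}_c/\mathfrak{a}_{c+1}$ nilpotent and $p^c,\xi^c\in\mathfrak{a}_c$, such that
\[ S^{s\Ny}=\varinjlim_c\Spec(B/\mathfrak{a}_c)/\Gm\subset S^{\Ny} \]
on nilperfect rings. Moreover:
\begin{enumerate}
\item For fixed $c$ and $i$, we have $t^{m-i}B^m\subset\mathfrak{a}_c$ for $m\gg0$.
\item For fixed $m$ and $n$, the ideal $\mathfrak{a}_c$ maps to zero in $B_m/p^nB_m$ for $c\gg0$.
\end{enumerate}
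\end{proposition}

\begin{proof}
We use the notation of Construction~\ref{cons:ON}. Lift $f_j$ to an element $[x_j]+pb_j$ of $\ainf$. Subtracting $\xi b_j$ gives another lift, $a_j=[x_j]-[\pi]\epsilon b_j$. By the definition of $S^{\Ny}$, we have a $\Gm$-equivariant identification on discrete rings,
\begin{equation}\label{eq:closed} \Spf B=\{(z_j)\in M^r: d(z_j)=a_j\}, \end{equation}
over $\Spf B(O)$. At any point of $\Spf B$, the zeroth component of $a_j=d(z_j)$ is nilpotent, and hence so is $[x_j]$. Thus $a_j$ lies in $\hw$ and maps to zero in $\qperf$.

By Proposition~\ref{prop:perfectoid}, $S^{s\Ny}$ is described in the same way, with $(z_j,c_j)\in\sM$ in place of $z_j$. The equation in $\qperf$ reads $pc_j=0$. By (S3) it forces $c_j=0$. So $S^{s\Ny}\subset S^{\Ny}$ is the locus where all $z_j$ lie in $\hat{M}$. Let $\mathfrak{a}_c$ be the ideal of the closed subscheme of \eqref{eq:closed} defined by $p^c$, $\xi^c$, and the functions on $M^r$ of Teichm\"uller weight $\geq c$. These ideals are graded, since the Teichm\"uller action commutes with $\Gm$. This proves the first assertion.

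\emph{Proof of (1).}
The module $M$ is defined over the noetherian ring $\ZZ_{(p)}[u]$, where its functions embed into those of $\gas\times W$. So each weight space of functions on $M^r$ is a finite module. Hence $B/\mathfrak{a}_c$ is a finite graded $B(O)$-module, say generated in degrees $\leq l$. For $m\geq l$, its elements of degree $m$ are divisible by $u^{m-l}$. Since $ut=\xi$, we have $t^{m-i}u^{m-l}\in(\xi^c)$ for $m\gg0$.

\emph{Proof of (2).}
The graded ring $D=B_m/p^nB_m$ vanishes in degrees $\geq m$. In particular, $u$ and $\xi$ are nilpotent in it. Let $z=z_j\in M(D)$ be the tautological point, which is $\Gm$-equivariant. We must show that $z\in\hat{M}(D)$, and we may check this on a flat cover.

Consider the map $M\to W$ given by $(v,w)\mapsto F(w)$; its kernel is $\gas$. The image of $z$ is invariant, so it lies in $W(D^0)$. After a faithfully flat extension of $D^0$, which preserves the grading on $D$, this image is $F(w)$ for some $w\in W(D^0)$. Then $z=(v,w)$ with $v\in\gas(D)$ equivariant. The $i$th divided power of $v$ has degree $i$, so it vanishes for $i\geq m$. Thus $v\in\gahs(D)$, and therefore
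\[ \xi w=a_j-tv\in\hw(D). \]

Now forget the grading and pass to a nilperfect cover. Since $\xi=p$ in $Q$, the image of $w$ in $Q$ is killed by $p$. By (S2), $F(w)\in\hw$. By (S1), we can locally write $w=w_1+w_2$ with $w_1\in\hw$ and $w_2\in\gas$. Then $z=(v+uw_2,w_1)$ by \eqref{eq:M}. As $u$ is nilpotent, $uw_2\in\gahs$. So $z\in\hat{M}$.
\end{proof}

Let $\widehat{\Delta}_S=\varprojlim_m\Delta_S/N^m$, and let $\widehat{B}$ be the Rees algebra of its filtration.

\begin{corollary}\label{cor:shearedchart}
Let $S$ be regular semiperfectoid. Then $S^{s\Delta}$ is the formal spectrum of $\widehat{\Delta}_S$, for the topology defined by the ideals $(p^n)+N^m$. Moreover,
\[ \Perf(S^{s\Delta})=\Perf(\widehat{\Delta}_S),\qquad \Perf(S^{s\Ny})=\bigcup_{[a,b]}\Perf_{[a,b]}(\widehat{B}). \]
\end{corollary}

\begin{proof}
By (1) and (2) of Proposition~\ref{prop:shearedchart}, the degree $i$ parts of the $\mathfrak{a}_c$ define the same topology on $N^i$ as the subgroups $p^nN^i+N^m$. The same holds on $\Delta_S$ for the degree zero parts of the $\mathfrak{a}_c[1/t]$. This gives the first assertion. Each $N^i/N^m$ is $p$-complete with bounded $p$-power torsion, by Theorem~\ref{thm:input}(4). So $\widehat{B}$ is the degreewise limit of the $B/\mathfrak{a}_c$.

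As in Proposition~\ref{prop:chart}, Lemma~\ref{lem:weights} applies to the reduction of $B\to S$ modulo $\mathfrak{a}_c$. By nilpotence, the weights of a compatible system of perfect graded $B/\mathfrak{a}_c$-modules do not depend on $c$. Both formulas now follow from Lemma~\ref{lem:patch}(2).
\end{proof}

\subsection{Comparison of perfect complexes}

\begin{proof}[Proof of Theorem~\ref{thm:sheared}]
We may assume that $X=\Spf R$, where $R$ is the quotient of $W(k)\langle x_1,\dots,x_e\rangle$ by a finite Koszul-regular sequence. Let $R\to S^0$ be obtained by adjoining compatible $p$-power roots of $p$ and of the $x_i$. Its \v{C}ech nerve $S^\bullet$ consists of quasiregular semiperfectoid rings.

These rings are regular. Indeed, $S^0$ is the quotient of a perfectoid ring by the given sequence. The ring $S^q$ is obtained from $S^0$ by adjoining finitely many variables with all their $p$-power roots, and imposing one equation for each.

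By definition, $(S^\bullet)^{s\Ny}$ is the \v{C}ech nerve of $(S^0)^{s\Ny}\to R^{s\Ny}$, and this map is a flat cover by Corollary~\ref{cor:covers}. The same then holds for $(-)^{s\Delta}$. By descent on both sides, we are reduced to the case of a regular semiperfectoid ring $S$.

We have $\varphi(N^m)\subset I^m$, and $\Delta_S$ is $(p,I)$-complete. So $\varphi:B\to B'=\bigoplus_iI^i$ extends continuously to a map $\widehat{\varphi}:\widehat{B}\to B'$. Base change along $\widehat{\varphi}$ is a functor
\[ s:\Perf_{[a,b]}(\widehat{B})\longrightarrow\Perf(\Delta_S), \]
whose restriction to $\Perf_{[a,b]}(B)$ is $\sigma$.

By Proposition~\ref{prop:shearedchart}, the sheared stacks are substacks of the usual ones, and the sheared maps $j_{\mathrm{dR}}$ and $j_{\mathrm{HT}}$ are the restrictions of the usual maps. By continuity, under Corollary~\ref{cor:shearedchart} the sheared $j_{\mathrm{dR}}^*$ inverts $t$, and the sheared $j_{\mathrm{HT}}^*$ is $s$ followed by base change to $\widehat{\Delta}_S$.

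Finally, $B$ and $\widehat{B}$ have the same truncations. Applying Lemma~\ref{lem:cartesian} to both gives
\[ \Perf_{[a,b]}(B)=\Perf_{[a,b]}(\widehat{B})\times_{\Perf(\widehat{\Delta}_S)}\Perf(\Delta_S). \]
Apply Lemma~\ref{lem:formal} to this square and the functor $s$, and take the union over $[a,b]$. By Proposition~\ref{prop:chart} and Corollary~\ref{cor:shearedchart}, the result is the equivalence $\Perf(S^{\Syn})\xrightarrow{\sim}\Perf(S^{\sSyn})$.
\end{proof}

\begin{thebibliography}{BKMVZ}

\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).

\bibitem[Bha]{Bha} B.~Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton, 2022.

\bibitem[BKMVZ]{BKMVZ} B.~Bhatt, A.~Kanaev, A.~Mathew, V.~Vologodsky, and M.~Zhang, \emph{Sheared prismatization}, in preparation.

\bibitem[BL]{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

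\bibitem[BMV]{BMV} B.~Bhatt, A.~Mathew, and V.~Vologodsky, \emph{Sheared Witt vectors}, arXiv:2607.01178.

\bibitem[BMS1]{BMS1} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BMS2]{BMS2} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[CMM]{CMM} D.~Clausen, A.~Mathew, and M.~Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).

\bibitem[Dri24]{Dri24} V.~Drinfeld, \emph{Prismatization}, Selecta Math. 30 (2024).

\bibitem[Dri25]{Dri25} V.~Drinfeld, \emph{Ring stacks conjecturally related to the stacks $\mathrm{BT}_n^{G,\mu}$}, arXiv:2510.04958.

\bibitem[DM]{DM} B.~I.~Dundas and M.~Morrow, \emph{Finite generation and continuity of topological Hochschild and cyclic homology}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

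\bibitem[GM]{GM} Z.~Gardner and K.~Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, arXiv:2412.10226.

\bibitem[HL]{HL} M.~Hoff and E.~Lau, \emph{Sheared displays and $p$-divisible groups}, arXiv:2601.12565.

\bibitem[Lau]{Lau} E.~Lau, \emph{Higher frames and $G$-displays}, Algebra Number Theory 15 (2021).

\bibitem[Lur04]{DAG} J.~Lurie, \emph{Derived algebraic geometry}, Ph.D. thesis, MIT, 2004.

\bibitem[Lur18]{SAG} J.~Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[Mil]{Mil} J.~S.~Milne, \emph{Duality in the flat cohomology of a surface}, Ann. Sci. \'Ec. Norm. Sup\'er. 9 (1976).

\bibitem[TV]{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[Zin]{Zin} T.~Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002).

\end{thebibliography}

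\end{document}
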